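\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\renewcommand{\L}{\mathbb L}
\renewcommand{\O}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\ot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Loc}{Loc}

\begin{document}
\title{Overconvergence of sections of $p$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

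\begin{abstract}
We show that on a rigid space without boundary over a $p$-adic field, every section of a $p$-adic local system over an affinoid, or just at a divisorial point, extends to a strict neighborhood. No de Rham hypothesis is needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Overconvergence is what allows $p$-adic Galois representations to be studied through differential equations. By Cherbonnier--Colmez \cite{CC}, the \'etale $(\varphi,\Gamma)$-module of any representation is defined on a genuine annulus in the period variable $\pi$. Relative versions, for $\Z_p$-local systems on rigid spaces, are proved in \cite{AB} and \cite{DMY1}. Du--Liu \cite{DL} have recast the theorem as a statement about Laurent $F$-crystals, which frees it from the choice of a tower.

All of these results concern the period variable. A local system also depends on the coordinates of the space, and overconvergence in these variables means analytic continuation: a local system on an affinoid is overconvergent if it extends to a strict neighborhood. The first question about any such notion is whether it is a property or an extra structure, that is, whether morphisms overconverge automatically. In the period variable this is the easy half of \cite{CC}. In the geometric variables it is much harder, and for $F$-isocrystals the answer is the following theorem of de Jong and Kedlaya.

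\begin{theorem}[{\cite[Theorem 1.1]{dJ}, \cite[Theorem 1.1]{KedFF}}]\label{thm:dJK}
Let $U$ be a smooth connected curve over a perfect field of characteristic $p$. Restriction from overconvergent $F$-isocrystals on $U$ to $F$-isocrystals at the generic point of $U$ is fully faithful.
\end{theorem}

We prove the counterpart of this theorem for all $p$-adic local systems in mixed characteristic. We use Berkovich spaces, so strict neighborhoods are just neighborhoods. A point is \emph{divisorial} if it lies in the Shilov boundary of an affinoid domain. A section of a local system at a point is a Galois invariant vector of the stalk.

\begin{theorem}\label{thm:main}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, let $X$ be a $K$-analytic space without boundary, and let $\L$ be a $\Z_p$-local system on $X$. If $Z\subset X$ is a compact analytic domain or a divisorial point, then
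$$
\varinjlim_{W\supset Z}H^0(W,\L)\longrightarrow H^0(Z,\L)
$$
is bijective, where $W$ runs over the open neighborhoods of $Z$.
\end{theorem}

The space $X$ may be singular, and may for instance be proper, Stein or algebraic. Modulo $p^n$, a section over $Z$ extends to some neighborhood for formal reasons. The theorem says that one neighborhood works for all $n$. This is false for sub-local systems: over the ordinary locus of a modular curve, the canonical subgroups of order $p^n$ exist only on shrinking neighborhoods. It is also false for sections in equal characteristic, cf.\ Appendix~\ref{app}.

Let $\Loc(Z^\dagger)$ be the category of germs along $Z$ of $\Z_p$-local systems. If $Z$ is connected, let $G_Z$ be the Zariski closure of the monodromy of $\L|_Z$. Let $G_Z^\dagger$ be the common value of this closure over all small connected neighborhoods of $Z$.

\begin{corollary}\label{cor:main}
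\begin{enumerate}
\item The functor $\Loc(Z^\dagger)\to\Loc(Z)$ is fully faithful and injective on $\mathrm{Ext}^1$.
\item In every representation of $G_Z^\dagger$, the vectors fixed by $G_Z$ are fixed by $G_Z^\dagger$. If $G_Z$ is reductive or nilpotent, then $G_Z=G_Z^\dagger$.
\end{enumerate}
\end{corollary}

Thus an overconvergent structure is unique when it exists. Moreover, if two local systems have isomorphic stalks at one divisorial point, then they are isomorphic near that point.

The closest earlier work concerns de Rham local systems. Diao--Moon--Yao \cite{DMY1} attach to them a relative version of Berger's differential equation \cite{Ber02}, and relative monodromy theorems are proved in \cite{DMY2} and \cite{Du}. For non de Rham local systems, Petrov \cite{Pet} treats the geometrically irreducible ones on algebraic varieties, building on \cite{LZ} and \cite{Shi}. His argument uses a comparison theorem on a compactification, which an affinoid does not provide.

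\medskip
\noindent
\textbf{Where the difficulty lies.} A general local system has no $F$-isocrystal attached to it. Its $(\varphi,\Gamma)$-module is a family of connections parametrized by $\pi$, and Frobenius moves the parameter. So no member of the family comes with a Frobenius structure, and without one Theorem~\ref{thm:dJK} fails \cite{Abe}. In the other direction, the Sen weights may be Liouville numbers, so the differential equation in $\pi$ has no index either.

\medskip
\noindent
\textbf{Idea of proof.} We show that a given section lies in an overconvergent $F$-isocrystal hidden inside the $(\varphi,\Gamma)$-module. The main case is the Gauss point of an annulus. In \S\ref{sec:annuli} we measure the failure to be de Rham by a horizontal endomorphism $\tau$, as Petrov does. It kills the section, but it exists only formally along $t=0$. The key result is a finiteness theorem in \S\ref{sec:finite}, which writes $\tau$ as a combination of analytic endomorphisms. Here we turn the motion of the parameter to our advantage: radii of convergence are convex in the parameter and exponents are constant, so Frobenius forces the former to be linear and the latter to be rational. In \S\ref{sec:gauss} the analytic endomorphisms cut out a de Rham submodule containing the section, and this submodule produces the $F$-isocrystal. The general case is deduced in \S\ref{sec:general}.

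\medskip
\noindent
\textbf{Notations and conventions.} Analytic spaces are Hausdorff and strictly analytic, and so are analytic domains. Valuations satisfy $v(p)=1$, and intervals have rational endpoints. The letter $C$ denotes a constant which may change from line to line.

\section{$(\varphi,\Gamma)$-modules over annuli}\label{sec:annuli}
In \S\S\ref{sec:annuli}--\ref{sec:gauss} we take $K=W(k)[1/p]$ with $k$ algebraically closed. Let $\eta$ be the Gauss point of the $x$-line, and let $F$ be its residue field, the completion of $K(x)$.

Let $I\subset(0,1)$ be an interval, and let $J$ be a closed interval with $0$ in its interior. Put
$$
A_I=\{v(\pi)\in I\},\qquad Y_{I,J}=\{v(\pi)\in I,\ v(x)\in v(\pi)J\},\qquad X_J=\{v(x)\in \tfrac{p}{p-1}J\}.
$$
Write $q=1+\pi$ and $t=\log q$. The Frobenius of $K$ and the rule $(q,x)\mapsto(q^p,x^p)$ define a finite \'etale map $\varphi\colon Y_{I/p,J}\to Y_{I,J}$. The group $\Gamma=\Z_p\rtimes\Z_p^\times$ acts by $(q,x)\mapsto(q^c,q^ax)$.

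\begin{definition}
A $(\varphi,\Gamma)$-module is a vector bundle $D$ on $Y_{(0,s_0),J}$, for some $s_0>0$, with a continuous action of $\Gamma$ and an equivariant isomorphism $\varphi^*D\simeq D$ over $Y_{(0,s_0/p),J}$.
\end{definition}

We decrease $s_0$ whenever convenient. We write $D_F$ for the pullback of $D$ along the flat map $A_{(0,s_0),F}\to Y_{(0,s_0),J}$.

For a rational domain $W\subset X_J$, let $W_\infty$ be the perfectoid $\Gamma$-cover obtained by adjoining all $p$-power roots of $1$ and of $x$. Its Fargues--Fontaine curve is a quotient $\widetilde Y(W)/\varphi^{\Z}$. Put $q=[\varepsilon]$ and $x=[x^\flat]$ on $\widetilde Y(W)$, and let $\widetilde Y_I(W)$ be the locus $v(\pi)\in I$. We get a map $\iota\colon\widetilde Y_I(W)\to Y_{I,J}$.

\begin{proposition}\label{prop:D}
Let $\L$ be a $\Z_p$-local system on $X_J$. There is a $(\varphi,\Gamma)$-module $D$ with an equivariant isomorphism $\iota^*D\simeq\L\otimes\O$. Every $w\in H^0(\eta,\L)$ comes from a section of $D_F$ fixed by $\varphi$ and $\Gamma$.
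\end{proposition}
\begin{proof}
This is the relative Cherbonnier--Colmez theorem, cf.\ \cite[Theorem 1]{DMY1} for annuli in the unit disc and \cite{AB} for $\eta$. As our annulus straddles the unit circle, we recall the argument. Fix a closed $I$ such that $I\cap I/p$ has nonempty interior.

The bundle $\L\otimes\O$ is free on $\widetilde Y_I(X_J)$. Indeed, it comes from a $\varphi$-module over the integral extended Robba ring \cite[Theorem 8.5.3]{KL}. The reduction of this module modulo $p$ is defined over the ring of a closed annulus in characteristic $p$, which is a principal ideal domain.

Functions on $\widetilde Y_I(X_J)$ are series $\sum_{a\in\Z[1/p]}b_ax^a$, with $b_a$ in the corresponding period ring of $K(\mu_{p^\infty})$. Let $\gamma=1\in\Z_p\subset\Gamma$. For $a\notin p^{-m}\Z$, the operator $\gamma^{p^m}-1$ multiplies $x^a$ by $q^{p^ma}-1$, a unit whose valuation is everywhere between $0$ and $1$. Hence the truncations to $a\in p^{-n}\Z$ satisfy the Tate--Sen conditions. By \cite[\S3.2]{BC} the module descends, uniquely for $n\gg0$, to the series in $x^{1/p^n}$.

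The cyclotomic normalized traces satisfy the Tate--Sen conditions for each Gauss valuation \cite[Proposition 1.1.12]{Ber08}. Applied to the coefficients $b_a$, they descend the module further to $\varphi^{-n}(\O(Y_{I/p^n,J}))$ for some larger $n$. Now apply $\varphi^n$. Uniqueness of the descent gives the Frobenius structure on the overlap, and pulling back by $\varphi$ spreads the module over an interval $(0,s_0)$.

The same two steps work over $\eta$. They show that a $\Gamma$-invariant vector is defined at a finite level $n$ \cite[Lemme 3.2.5]{BC}. The last claim follows, since $w=\varphi^n(w)$.
\end{proof}

\subsection{Removing the poles of the connection}
The Lie algebra of $\Gamma$ gives two operators on a $(\varphi,\Gamma)$-module $D$, lying over $tq\frac{\partial}{\partial q}$ and $tx\frac{\partial}{\partial x}$. We call them $\Theta$ and $t\partial$. Thus $\partial$ acts on $D[1/t]$, and
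$$
\Theta\partial=\partial\Theta,\qquad \Theta\varphi=\varphi\Theta,\qquad \partial\varphi=p\varphi\partial .
$$
For a closed point $z$ of $A_{(0,s_0)}$, let $\widehat D_z$ be the completion of $D$ along the fiber over $z$. The next lemma combines Berger's modification \cite{Ber02} with the operator used in \cite{Shi} and \cite{Pet}.

\begin{lemma}\label{lem:E}
There is a vector bundle $E$ with $t^cD\subset E\subset t^{-c}D$ for some $c$, stable under $\Theta$ and $\partial$, such that $\varphi^*E=E$. Moreover, for each zero $z$ of $t$ there is $\tau_z\in\End(\widehat E_z)$ such that:
\begin{enumerate}
\item $\tau_z$ commutes with $\partial$, and $\Theta(\ker\tau_z)\subset t\widehat E_z$;
\item every section $w$ of $D_F$ with $\Theta w=0$ lies in $E_F$ and satisfies $\tau_z(w)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z$ be the zero of $t$ in $A_{(0,s_0)}$ with the largest value of $v(\pi)$, and let $S$ be the ring of the fiber over $z$. The completed ring is $S[\![t]\!]$, and $\Theta$ acts on it as $t\frac{d}{dt}$.

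The eigenvalues of $\Theta$ on $\widehat D_z/t$ are constant, as in \cite{Shi}. To see this, let $\kappa$ be one of them, in an algebraic closure $\Omega$ of $\Frac S$. The generalized $\kappa$-eigenspace of $\Theta$ in $\widehat D_z\otimes\Omega(\!(t)\!)$ is nonzero, finite dimensional over $\Omega$, and stable under $\partial$. Taking the trace of $[\partial,\Theta]=0$ on it gives $\partial\kappa=0$.

Choose a finite set $\Sigma\subset\overline K$ which contains $0$, is Galois stable over $K(z)$, has no two elements congruent modulo $\Z$, and represents every eigenvalue modulo $\Z$. This is possible because distinct Galois conjugates never differ by an integer. Let $M\subset\widehat D_z[1/t]$ consist of the elements killed by a polynomial in $\Theta$ with roots in $\Sigma$. It is stable under $\partial$.

For $|j|\geq j_0$, no eigenvalue of $\Theta$ on $t^j\widehat D_z/t^{j+1}\widehat D_z$ lies in $\Sigma$. So $M$ maps isomorphically to the $\Sigma$-primary summand of $t^{-j_0}\widehat D_z/t^{j_0}\widehat D_z$, and is finite projective over $S$. The sets $\Sigma+j$ are disjoint and contain all the eigenvalues, and their primary parts are the $t^jM$. Hence $\widehat D_z[1/t]=M(\!(t)\!)$.

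Put $\widehat E_z=M[\![t]\!]$, and let $\tau_z$ be the $S[\![t]\!]$-linear extension of $\Theta|_M$. On $\ker\tau_z=M^{\Theta=0}[\![t]\!]$ we have $\Theta=t\frac{d}{dt}$, which gives (1). Since $\Theta$ is invertible on $t^jM$ for $j\neq0$, we get (2). The other zeros of $t$ are the preimages of $z$ under the powers of $\varphi$, and there we pull back $M$. Let $E$ be the modification of $D$ along $t=0$ with these completions.
\end{proof}

\section{Finiteness of horizontal sections}\label{sec:finite}
This section proves the following theorem.

\begin{theorem}\label{thm:finite}
Let $M$ be a vector bundle on $Y_{(0,s_0),J_0}$ with a connection $\partial$ over $x\frac{\partial}{\partial x}$ and an isomorphism $\varphi^*M\simeq M$ such that $\partial\varphi=p\varphi\partial$. After decreasing $s_0$, there is $J\subset J_0$ such that:
\begin{enumerate}
\item the modules $H_I=M(Y_{I,J})^{\partial=0}$ define a coherent sheaf $\cH$ on $A_{(0,s_0)}$;
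\item for each closed point $z$, every horizontal section of $\widehat M_z$ restricts over $J$ to an element of $\widehat{\cH}_z$.
\end{enumerate}
\end{theorem}

\subsection{Differential modules on annuli}
Let $M$ be a differential module of rank $n$ on an annulus over a complete extension of $\Q_p$, for the derivation $\partial=u\frac{d}{du}$. We call $M$ \emph{regular} if it has a basis on which $\partial$ acts by a constant matrix with eigenvalues in $\Q$. At a Gauss point, we write the intrinsic subsidiary radii as $p^{-h_i}$, with $h_1\geq\dots\geq h_n\geq0$. We need the following facts from \cite{Ked}.

\begin{itemize}
\item[(a)] At a Gauss point $M=M_0\oplus M_1$, where the $h_i$ are zero on $M_0$ and positive on $M_1$. Consequently $\partial$ is bijective on $M_1$, with bounded inverse. On $M_0$ the operator $\binom{\partial}{j}$ has norm $O(j^{n-1})$ (Theorems 10.6.2 and 18.2.1).
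\item[(b)] The $h_i$ are continuous and piecewise affine in $v(u)$, and the sums $h_1+\dots+h_m$ are convex. If on an open annulus $h_1+\dots+h_m$ is affine and $h_m>h_{m+1}=0$, then the decomposition in (a) is defined on that annulus (Theorems 11.3.2 and 12.4.2). The same holds for a derivation of rational type of the base field, such as $\frac{d}{du}$ on a Gauss completion of $K(u)$ \cite[Theorems 2.2.6 and 2.3.5]{KX}.
\item[(c)] Pullback along $u\mapsto u^p$ replaces $h_1$ by at most $\max(h_1/p,h_1-1)$. If $h_1<p/(p-1)$, it divides every $h_i$ by $p$ (\S\S10.3--10.4).
\item[(d)] Suppose all $h_i$ vanish on an open annulus. Then $\zeta\in\mu_{p^\infty}$ acts by $\zeta^*=\sum_j(\zeta-1)^j\binom{\partial}{j}$. We say $\alpha\in\Z_p^n$ is an \emph{exponent} if the following holds on some closed subannulus of positive width: for each $m\geq1$ there are $n$ sections of norm at most $p^{Cm}$, on which $\mu_{p^m}$ acts by the characters $\zeta^{\alpha_i}$, and whose wedge product has norm at least $p^{-Cm}$ at every Gauss point. Two exponents $\alpha,\beta$ are weakly equivalent: for each $m$, after a permutation, $\alpha_i-\beta_i$ is congruent modulo $p^m$ to an integer of size $O(m)$. If $M$ has a rational exponent, it is regular (\S\S13.4--13.6).
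\item[(e)] If $M$ is defined over a Robba ring and has a Frobenius structure, then for small $v(u)$ the $h_i$ are proportional to $v(u)$ and $M_0$ is regular (\S\S12.6, 13.6 and 17.2--17.3).
\end{itemize}

Let $M$ be regular on a closed annulus $A$, with eigenvalues in $b^{-1}\Z$, and let $A'$ be a closed annulus in the interior of $A$. Every section is a sum $e=\sum_{a\in b^{-1}\Z}e_a$ with $(\partial-a)^ne_a=0$, and $|e_a|_{A'}\leq C\theta^{|a|}|e|_A$ for some $\theta<1$. The next lemma computes $e_a$ by a formula which makes sense in families. The device comes from \cite[\S\S3.4--3.5]{KedSS}.

\begin{lemma}\label{lem:average}
There are polynomials $Q_{a,l}\in\Q[T]$, depending only on $n,b,a,l$, of degree $O(l)$ and with coefficients of norm at most $C^l$, such that $|Q_{a,l}(\partial)e-e_a|_{A'}$ tends to $0$ geometrically as $l\to\infty$.
\end{lemma}
\begin{proof}
Put $R_l=\binom{l+T}{l}\binom{l-T}{l}$, $Q_l=(1-(1-R_l)^n)^n$ and $Q_{a,l}=Q_l(b(T-a))$. Then $Q_l\equiv1$ modulo $T^n$, and $Q_l\equiv0$ modulo $(T-j)^n$ for integers $0<|j|\leq l$. Also $Q_l$ is integer valued. Expanding it in binomial polynomials gives the bound on its coefficients, and shows that its first $n$ Taylor coefficients at any integer have norm $O(l^n)$. So the error is $O(l^n\theta^{l/b})$.
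\end{proof}

\subsection{The connection near a general ray}
Let $M$ be as in Theorem~\ref{thm:finite}. Let $h_i(s,r)$ be its invariants at the Gauss point $v(\pi)=s$, $v(x)=rs$. By (c), after decreasing $s_0$ we have
\begin{equation}\label{eq:homog}
h_i(s/p,r)=h_i(s,r)/p .
\end{equation}
Fix a rational $s_*\in(0,s_0)$. Call a rational number $r$ in the interior of $J_0$ \emph{general} if all the functions $h_i(s_*,\cdot)$ are affine near $r$. This excludes finitely many values.

\begin{lemma}\label{lem:ray}
Let $r$ be general, let $I\subset(0,s_0)$ be closed, and put $Z_\delta=\{v(\pi)\in I,\ |v(x)-rv(\pi)|\leq\delta\}$. For all small rational $\delta>0$:
\begin{enumerate}
\item every horizontal section of $M$ on $Z_0$ extends to $Z_{2\delta}$;
\item for every $\omega\in M(Z_\delta)$ there are $e\in M(Z_0)$ and $\omega'\in M(Z_{2\delta})$ with $\omega=\partial e+\omega'$ on $Z_0$.
\end{enumerate}
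\end{lemma}
\begin{proof}
We may adjoin a root of $\pi$, as both claims descend by taking traces. So we can use the coordinate $u=x/\pi^r$, and we label Gauss points by $(v(\pi),v(u))$.

\emph{Step 1: splitting $M$.} Let $F'$ be the completion of $K(u)$ at $v(u)=0$, and let $F_s$ be the completion of $K(\pi)$ at $v(\pi)=s$. Apply (b) to the $\pi$-annulus over $F'$. The sums $h_1+\dots+h_m$ are convex in $s$ and satisfy \eqref{eq:homog}, so they are linear in $s$. Hence the decomposition (a) extends over $A_{(0,s_0),F'}$. Since $r$ is general and $h_i\geq0$, the $h_i$ which vanish at $(s_*,0)$ vanish at $(s_*,y)$ for all small $y$. So the decomposition also extends over a small $u$-annulus over $F_{s_*}$.

Choose $0<s_1<s_2<s_0$ such that $(s_1,s_2)$ contains $I$, $s_*$ and $s_*/p$. For small $\epsilon$, let $\Delta$ be the affinoid given by the convex hull of the four points $(s_1,0)$, $(s_2,0)$ and $(s_*,\pm\epsilon)$. We claim that $M=M_0\oplus M_1$ on $\Delta$.

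Write $\End(M)$ as a summand of a free module, and let $f$ be a coordinate of the projector onto $M_0$. The residue field at $(s_*,0)$ contains $F_{s_*}\ot_KF'$ isometrically. Let $C_1\subset F_{s_*}$ and $C_2\subset F'$ be the closures of the Laurent polynomials. We have seen that $f$ lies in both $C_1\ot F'$ and $F_{s_*}\ot C_2$. As $K$ is discretely valued, $C_1$ and $C_2$ have closed complements, so $f\in C_1\ot C_2$. Thus $f$ is a Laurent series in $\pi$ and $u$. It converges at the four vertices, hence on $\Delta$. This proves the claim.

\emph{Step 2: $\partial$ is bijective on $M_1(Z_0)$.} By (a) it is bounded below at the two Shilov points of $Z_0$, so it is injective with closed image. Given $\omega\in M(\Delta)$, form $M'=M\oplus\O e'$ with $\partial e'=\omega$. Its invariants are those of $M$ together with one zero. So the argument of Step 1 splits $M'$ on a smaller polygon, which still contains $Z_0$. The summand $M'_0$ surjects onto $M'/M$, so it contains $e'-e$ for some section $e$ of $M$. Then $\omega-\partial e\in M_0$. Hence the image of $\partial$ contains the dense subspace $M_1(\Delta)$ of $M_1(Z_0)$.

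\emph{Step 3: $M_0$ is regular over each $F_s$ with $s_1<s<s_2$.} We run Dwork's construction of exponents in the family, cf.\ \cite{KedFam} and \cite{Wang}. Let $n$ now be the rank of $M_0$. The Shilov points of $\Delta$ are its vertices, so $\binom{\partial}{j}$ has norm $O(j^{n-1})$ on $M_0(\Delta)$ by (a). Thus the $h_i$ of $M_0$ vanish at every Gauss point of $\Delta$. Also the projectors
$$
\Pi_{m,a}=p^{-m}\sum_{\zeta\in\mu_{p^m}}\zeta^{-a}\zeta^*\qquad(a\in\Z/p^m)
$$
have norm at most $p^{Cm}$, and $\Pi_{m,a}$ is the sum of the $\Pi_{m+1,a'}$ over the lifts $a'$ of $a$.

Choose $e_1,\dots,e_n\in M_0(\Delta)$ and a linear form $\lambda$ on $\det M_0$ with $\lambda(e_1\wedge\dots\wedge e_n)\neq0$. By multilinearity we can choose $\alpha\in\Z_p^n$, one digit at a time, such that the norm of
$$
f_m=\lambda(\Pi_{m,\alpha_1}e_1\wedge\dots\wedge\Pi_{m,\alpha_n}e_n)
$$
at $(s_*,0)$ does not decrease with $m$. The function $\log|f_m|$ is convex on the polygon, at most $Cm$, and bounded below at an interior point. So it is at least $-Cm$ on the whole polygon. Therefore the same $\alpha$ is an exponent of $M_0$ over every $F_s$.

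The module over $F_{s_*/p}$ is the Frobenius pullback of the module over $F_{s_*}$, so it also has the exponent $p\alpha$. By weak equivalence, $(p^{n!}-1)\alpha_i$ is congruent modulo $p^m$ to an integer of size $O(m)$, for every $m$. These integers are eventually constant, so $\alpha_i\in\Q$. Now use (d).

\emph{Step 4.} Take $\delta$ such that $Z_{3\delta}$ lies over the interior of the polygon. Let $P$ be the sum of the kernels of $(\partial-a)^n$ on $M_0(Z_{2\delta})$, for rational $0\leq a<1$. Restriction to $u=1$ is injective on $P$, as one sees over $F_s$. So $P$ is free of rank at most $n$ over the principal ideal domain $\O(A_I)$.

Norms on $Z_{2\delta}$ are computed over the two endpoints of $I$, where $M_0$ is regular. So for $e\in M_0(Z_{3\delta})$, Lemma~\ref{lem:average} shows that $Q_{a,l}(\partial)e$ converges on $Z_{2\delta}$ to an element $e_a\in u^{\lfloor a\rfloor}P$, and $e=\sum_a e_a$. Hence $P\otimes\O(Z_{2\delta})\to M_0(Z_{2\delta})$ has dense image. The image is closed, so the map is surjective, and it is bijective by comparing ranks.

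For $j\neq0$ the operator $\partial$ is invertible on $u^jP$, and the norm of the inverse grows polynomially in $|j|$. This gives (1) and (2) for $M_0$, with $\omega'\in P$. Step 2 gives them for $M_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Choose general $r_-<0<r_+$ and put $J=[r_-,r_+]$. Fix a closed $I$ and set
$$
Y_\delta=\{v(\pi)\in I,\ r_-v(\pi)-\delta\leq v(x)\leq r_+v(\pi)+\delta\}.
$$
Take $\delta$ small enough for Lemma~\ref{lem:ray} at both rays. Then $Y_{2\delta}$ is the union of $Y_0$ and two collars $T^\pm$, which meet $Y_0$ in $Z_0^\pm$.

Let $\omega\in M(Y_\delta)$, and write $\omega=\partial e^\pm+\omega^\pm$ on $Z_0^\pm$ as in the lemma. By acyclicity, $e^\pm=e-g^\pm$ with $e\in M(Y_0)$ and $g^\pm\in M(T^\pm)$. Then $\omega-\partial e$ and $\omega^\pm-\partial g^\pm$ glue to a section on $Y_{2\delta}$. Give $M^\sharp=\{e\in M(Y_0)\mid\partial e\in M(Y_\delta)\}$ its graph norm. We have shown that
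$$
(\partial,\mathrm{res})\colon M^\sharp\oplus M(Y_{2\delta})\longrightarrow M(Y_\delta)
$$
is a surjection of Banach $\O(A_I)$-modules. By truncating in $x$, the map $\mathrm{res}$ is a limit of maps of finite rank. Surjectivity is stable under small perturbations, so $M(Y_\delta)/\partial M^\sharp$ is a finite $\O(A_I)$-module.

Let $f$ generate the ideal of a closed point $z\in A_I$, and let $f^c$ kill the $f$-power torsion of this finite module. Take a horizontal element of the $f$-adic completion of $M(Y_\delta)$, and represent it modulo $f^m$ by $e_m$. Then $\partial e_m=f^m\omega_m$, and the class of $\omega_m$ is killed by $f^m$. So $f^c\omega_m=\partial e'_m$ with $e'_m\in M^\sharp$. The elements $e_m-f^{m-c}e'_m$ lie in $H_I$ and converge $f$-adically to the given one. As $H_I/f^m$ injects into $M(Y_0)/f^m$, the given element lies in the completion $\widehat H_{I,z}$. This proves (2).

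Restriction to $x=1$ is injective on $H_I$, so $H_I$ is finite over $\O(A_I)$. Let $I'\subset I$ and $z\in A_{I'}$. The map $\widehat H_{I,z}\to\widehat H_{I',z}$ is injective, because both sides inject into the formal sections along the fiber. By Lemma~\ref{lem:ray}(1), elements of $H_{I'}$ extend past both rays, so the previous paragraph shows that the map is surjective. Hence $H_I\otimes\O(A_{I'})=H_{I'}$, which proves (1).
\end{proof}

\section{Overconvergence at the Gauss point}\label{sec:gauss}
We can now treat the basic case.

\begin{theorem}\label{thm:gauss}
Let $\L$ be a $\Z_p$-local system on $X_J$. Every $w\in H^0(\eta,\L)$ extends to a neighborhood of $\eta$.
\end{theorem}

Let $D$ and $E$ be as in \S\ref{sec:annuli}. We regard $w$ as a section of $E_F$, fixed by $\varphi$ and killed by $\partial$ and $\Theta$.

\subsection{A de Rham submodule}
\begin{proposition}\label{prop:N}
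After shrinking $s_0$ and $J$, there is a saturated coherent subsheaf $N\subset E$, stable under $\partial$ and $t^{-1}\Theta$, such that $\varphi^*N=N$ and $w\in N_F$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{thm:finite} to $\End(E)$, and restrict everything to the resulting $J$. Then $\tau_z\in\widehat\cH_z$ for every zero $z$ of $t$. Let $\cK\subset\cH$ be the annihilator of $w$. We claim that $\cK$ is coherent and that $\tau_z\in\widehat\cK_z$.

For closed $I$, the constants of $\partial$ in $\Frac\O(A_{I,F})$ are $\Frac\O(A_I)$. Indeed, the ideal of denominators of a constant is stable under $\partial$. It is generated by a monic $g\in F[\pi]$ with all its roots in the annulus. Comparing degrees gives $\partial g=0$, and $F^{\partial=0}=K$.

Now $H_I/\cK(A_I)$ is a free $\O(A_I)$-module of horizontal sections of $E_F$. Horizontal sections which are independent over the constants are independent over the whole field. So
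$$
(H_I/\cK(A_I))\otimes_{\O(A_I)}\O(A_{I,F})\longrightarrow E_F(A_{I,F})
$$
is injective. It stays injective when we shrink $I$ or complete at $z$. Hence $\cK$ is coherent, and $\widehat\cK_z$ is the annihilator of $w$ in $\widehat\cH_z$. The claim follows from Lemma~\ref{lem:E}(2).

Let $R$ be the module of all $\lambda\in\bigcup_sE^\vee(Y_{(0,s),J})$ with $\lambda(w)=0$. It is stable under $\varphi$, $\partial$ and $\Theta$. Choose a maximal linearly independent family $\lambda_1,\dots,\lambda_m$ in $R$, decrease $s_0$ so that they are all defined, and put $N=\bigcap_i\ker\lambda_i$. Then $N$ is saturated, $w\in N_F$, and every element of $R$ kills $N$ wherever it is defined. So $N$ is stable under $\partial$ and $\Theta$, and $N\subset\varphi^*N$. These two sheaves are saturated of the same rank, hence equal.

If $a$ and $\lambda$ are global sections of $\cK$ and $E^\vee$, then $\lambda\circ a\in R$. Our spaces are quasi-Stein, so both sheaves are generated by global sections. Thus $\cK$ kills $N$, and so $\tau_z$ kills $\widehat N_z$. By Lemma~\ref{lem:E}(1), $\Theta N\subset N\cap tE=tN$.
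\end{proof}

\subsection{The overconvergent $F$-isocrystal}
The sheaf $N$ carries the commuting operators $\partial$ and $\vartheta=\frac{\pi}{qt}\Theta$, the latter lying over $\pi\frac{\partial}{\partial\pi}$. It therefore has an integrable connection, and is a vector bundle. By (b) and (e), after decreasing $s_0$ we have $N_F=N_0\oplus N_1$ as $\vartheta$-modules. Here $N_0$ is regular, and the $h_i$ of $N_1$ are linear and positive. Fix $I=[s/p^2,s]$ in the interior of a closed interval $I'\subset(0,s_0)$.

The point $\eta$ has a basis of neighborhoods
$$
V=V_{g,\epsilon}=\{|x|\leq p^{\epsilon},\ |g(x)|\geq p^{-\epsilon}\},
$$
where $g\in W(k)[x]$ is monic, divisible by $x$, and separable modulo $p$. Put $B_V=\O(A_{I'}\times V)$ and $B=\O(A_{I',F})$. The union of the $B_V$ is dense in $B$. For $f\in B_{V_{g,\epsilon}}$ and $0<\theta<1$, the three circles inequality reads
\begin{equation}\label{eq:three}
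|f|_{V_{g,\theta\epsilon}}\leq|f|_B^{1-\theta}\,|f|_{V_{g,\epsilon}}^{\theta}.
\end{equation}
It holds for each Gauss norm in $\pi$ separately. In particular $|f|_V\to|f|_B$ as $V$ shrinks, and an element of $B_V$ which is a unit in $B$ becomes a unit for smaller $V$.

\begin{lemma}\label{lem:spread}
For small $V$, the submodule $N_0(A_{I',F})$ comes from a free $\vartheta$-stable direct summand $N_0'$ of the module $N(A_{I'}\times V)$.
\end{lemma}
\begin{proof}
Exactly as in Step 2 of Lemma~\ref{lem:ray}, $\vartheta$ is bijective on $\Hom(N_0,N_1)$ over $B$. Fix a basis adapted to $N_0\oplus N_1$, and let $c$ bound the inverse for the Gauss norms at both ends of $I'$. Approximate this basis closely by a basis defined over some $B_V$. In the new basis $\vartheta$ has a block matrix $(G_{ij})$ over $B_V$, with $G_{01}$ and $G_{10}$ as small as we like. The operator
$$
T(U)=\vartheta U+G_{11}U-UG_{00}
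$$
is still invertible on matrices over $B$, with the same bound $c$.

We claim that for small $V$ it is invertible over $B_V$, with inverse of norm at most $2c$. Choose $l$ with $2c|p^l|<1$. The ring $B_V$ is free over its subring of series in $\pi^{p^l}$, with orthogonal basis $\pi^j$ for $0\leq j<p^l$. Replace $\vartheta$ by the operator which is linear over this subring and sends $\pi^j$ to $j\pi^j$. This changes $T$ by at most $|p^l|$, and turns it into a finite matrix $T'$. The matrix $T'$ is invertible over $F$, with bound $c$. By \eqref{eq:three} it is invertible for small $V$, with bound $2c$. The claim follows.

The graph of a matrix $U$ is stable under $\vartheta$ if and only if $U=T^{-1}(UG_{01}U-G_{10})$. The right side is a contraction of the unit ball, both over $B$ and over $B_V$. The module $N_0$ is the graph of the fixed point over $B$, so it is defined over $B_V$.
\end{proof}

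\begin{proposition}\label{prop:w}
For small $V$, the section $w$ lies in $N(A_I\times V)$.
\end{proposition}
\begin{proof}
Take a basis of $N_0$ consisting of generalized eigenvectors of $\vartheta$, with eigenvalues $a_i\in[0,1)$. Approximate it by elements $e_i'\in N_0'$, and consider the sequences $Q_{a_i,l}(\vartheta)e_i'$ of Lemma~\ref{lem:average}. They converge geometrically on $A_{I,F}$, and they grow at most geometrically on $A_I\times V$. By \eqref{eq:three} they converge on $A_I\times V$ after shrinking $V$.

The limits $e_i$ span the same $F$-vector space as the original basis. So for small $V$ they form a basis of $N_0'$ on $A_I\times V$. The matrix $\nu$ of $\vartheta$ in this basis has entries in $F\cap\O(A_I\times V)=\O(V)$.

Let $P$ be the kernel of $\vartheta$ on $N(A_I\times V)$. The operator $\vartheta$ is injective on $N_1$, and $\nu+j$ is injective for integers $j\neq0$. So $P=\ker\nu$ is a direct summand of $\bigoplus_i\O(V)e_i$. This description does not change when $I$ is replaced by a subinterval. It also shows that $P\otimes_{\O(V)}F$ is the kernel of $\vartheta$ on $N_F(A_{I,F})$, which contains $w$.

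The operator $\partial$ commutes with $\vartheta$, so it acts on $P$. Frobenius commutes with $\Theta$. Working over $I\cap I/p$, it therefore gives an injective map $\varphi^*P\to P$ near $\eta$, which is an isomorphism for small $V$. Thus $P$ is a module with connection and Frobenius structure on a strict neighborhood of $\{|x|\leq1,\ |g|=1\}$. In other words, it is an overconvergent $F$-isocrystal on $\{g\neq0\}\subset\mathbb A^1_k$.

The element $w\in P\otimes F$ is horizontal and fixed by $\varphi$. By Theorem~\ref{thm:dJK}, it lies in $P$ after shrinking $V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
By Proposition~\ref{prop:w}, $t^cw$ is a section of $D$ on $A_I\times V$. It is divisible by $t^c$ over $F$, hence also on $A_I\times V$. So $w\in D(A_I\times V)$. For small $V$ this domain is stable under $\Gamma$. The identities $\gamma w=w$ for $\gamma\in\Gamma$, and $\varphi w=w$ over $I\cap I/p$, hold near $\eta$ because they hold over $F$.

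The compact space $\widetilde Y_I(X_J)$ maps continuously to $X_J$, and on the fiber over $\eta$ we have $|x|=|g(x)|=1$. So $\eta$ has a connected rational neighborhood $W$ with $\iota(\widetilde Y_I(W))\subset A_I\times V$. Then $\iota^*w$ is a $\Gamma$-invariant section of $\L\otimes\O$ on the Fargues--Fontaine curve of $W_\infty$. By \cite[Theorem 8.5.12]{KL} it is an element of
$$
H^0(W_\infty,\L[1/p])^\Gamma=H^0(W,\L[1/p]).
$$
It equals $w$ at $\eta$, and it is integral because $W$ is connected.
\end{proof}

\section{Overconvergence on general analytic spaces}\label{sec:general}
Let $K$ be as in Theorem~\ref{thm:main}, with uniformizer $\varpi$ and residue field $k$. Let $\D^d$ be the closed unit polydisc, with Gauss point $\eta$.

\begin{lemma}\label{lem:polydisc}
Let $\L$ be a $\Z_p$-local system on a closed polydisc of radius greater than $1$. Every section of $\L$ over $\D^d$ (resp.\ at $\eta$) extends to a neighborhood of $\D^d$ (resp.\ of $\eta$).
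\end{lemma}
\begin{proof}
Let $R_n$ be the ring of the finite \'etale cover $\L/p^n$. A section $w$ at $\eta$ is a compatible family of algebra maps $w_n$ from $R_n$ to the completion of $K(x_1,\dots,x_d)$.

Fix $j$, and complete $K(x_i:i\neq j)$ for the Gauss norm. Let $\Omega$ be a complete extension of this field with uniformizer $\varpi$, whose residue field $k'$ is an algebraic closure of $k(x_i:i\neq j)$. Restrict $\L$ to the $x_j$-disc over $\Omega$, and push it forward to the disc over $W(k')[1/p]$. By Theorem~\ref{thm:gauss}, $w$ extends to a neighborhood of the Gauss point of the disc over $\Omega$. So there are $\rho>1$ and $g\in\O_K[x_1,\dots,x_d]$ with nonzero reduction, independent of $n$ and $j$, with the following property. Each $f\in w_n(R_n)$, viewed as a function of $x_j$ over $\Omega$, is analytic on a connected affinoid containing $\{|x_j|\leq1,\ |g|=1\}$ and $\{1<|x_j|\leq\rho\}$.

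Suppose $w$ is a section over $\D^d$. Then $f=\sum_i a_ix^i$ is a power series, and $|a_i|\rho^{i_j}$ is bounded for each $j$. Taking the geometric mean over $j$, we see that $f$ converges on every polydisc of radius less than $\rho^{1/d}$. This radius does not depend on $n$, so $w$ extends.

Suppose now that $w$ is only a section at $\eta$, and scale $f$ to be integral. Every prime divisor of $k[x_1,\dots,x_d]$ involves some variable $x_j$, so the reduction of $f$ has poles only along $g=0$. Subtract a lift of this reduction, divide by $\varpi$, and repeat. This shows that $f$ is analytic on the affinoid $U=\{|g|=1\}\subset\D^d$, so $w$ is a section over $U$. It remains to apply Theorem~\ref{thm:main} to the compact domain $U$. The proof of that case below uses only the part of this lemma about $\D^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A section on a connected space is determined by its value at one point. This gives injectivity. It follows that extensions near finitely many compact sets agree near the intersections and glue. So surjectivity is local on $Z$, and we may assume that $X$ is reduced.

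First let $X$ be smooth of dimension $d$ and let $Z$ be a compact domain. We use a trick of Achinger \cite{Ach}. We may assume that $Z$ is an affinoid on which the functions defined near $Z$ are dense. We may also assume that $\Omega^1_Z$ has a basis $df_1,\dots,df_d$, where the $f_i$ are defined near $Z$ and $|f_i|_Z<1$.

Take a Noether normalization $(g_1,\dots,g_d)\colon Z\to\D^d$. Finiteness depends only on the reduction, so we may take the $g_i$ to be defined near $Z$. For large $m$, the functions $g_i^{p^m}+f_i$ define a finite \'etale map $\psi\colon Z\to\D^d$, which extends to an \'etale map on a neighborhood of $Z$.

A finite map has no boundary, so $Z$ is open in $\psi^{-1}(\D^d)$ \cite[\S2.5]{Berk}. Choose a compact neighborhood $W$ of $Z$ with $W\cap\psi^{-1}(\D^d)=Z$. The image of the topological boundary of $W$ misses an open polydisc of radius greater than $1$. Over that polydisc $\psi|_W$ is proper and \'etale, hence finite \'etale. Now apply Lemma~\ref{lem:polydisc} to $\psi_*\L$ and $\D^d$.

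For general $X$, work locally and choose a resolution $X'\to X$ \cite{Tem}. The pullback of a section over $Z$ extends to a neighborhood of the preimage of $Z$. By injectivity, its two pullbacks to $X'\times_XX'$ agree near the preimage of $Z$. By properness both statements hold over a neighborhood of $Z$ in $X$, so the extension descends. This settles the case of compact domains, and completes the proof of Lemma~\ref{lem:polydisc}.

Finally, let $\xi$ be a divisorial point. It lies in the smooth locus, and it is a Shilov point of an affinoid $Z$ with a map $\psi$ as above. The Shilov boundary of $Z$ is $\psi^{-1}(\eta)$. Extend a section at $\xi$ by zero on the rest of this fiber, and apply Lemma~\ref{lem:polydisc} to $\psi_*\L$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Full faithfulness is Theorem~\ref{thm:main} applied to the local system of homomorphisms. In particular a splitting of an extension over $Z$ extends to a neighborhood, which finishes (1).

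A representation of $G_Z^\dagger$ has a lattice stable under monodromy, so it gives a local system near $Z$. A vector fixed by $G_Z$ is, up to a scalar, a section over $Z$. It extends to a neighborhood, so it is fixed by $G_Z^\dagger$. A reductive or nilpotent subgroup is observable, that is, it is the stabilizer of a vector in some representation \cite{Gro}. This gives (2).
\end{proof}

\begin{remark}
Some hypothesis on $G_Z$ is needed for equality. On the ordinary locus of a modular curve, $G_Z$ is a Borel subgroup and $G_Z^\dagger=\mathrm{GL}_2$.
\end{remark}

\begin{remark}
We do not know whether Theorem~\ref{thm:main} holds over $\mathbb C_p$. The operator $\Theta$ is not available there, and we use it in Lemma~\ref{lem:E} and throughout \S\ref{sec:gauss}.
\end{remark}

\appendix
\section{Sections do not overconverge in equal characteristic}\label{app}
Let $K=\F_p(\!(\varpi)\!)$ and consider the Witt vector
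$$
a=\sum_{n\geq0}V^n[\varpi x^{n+1}]\in W(K[x]).
$$
The equation $\varphi(y)-y=a$ defines a $\Z_p$-torsor on the analytic affine line, hence an extension $\L$ of $\Z_p$ by $\Z_p$. On the closed unit disc, $y=-\sum_j\varphi^j(a)$ converges in each truncation, so the extension splits there.

Take a closed disc of radius $\rho>1$, and let $n$ be minimal with $|\varpi|\rho^{n+1}\geq1$. On this disc the first $n$ terms of $a$ are still in the image of $\varphi-1$. So modulo $p^{n+1}$ the torsor is induced by the Artin--Schreier torsor $y^p-y=\varpi x^{n+1}$. Up to a constant, the only formal solution is $-\sum_j(\varpi x^{n+1})^{p^j}$, which diverges on the disc. Hence the splitting over the unit disc is a section of $\L$ which extends to no neighborhood.

\end{document}
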